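\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbf{R}}
\def\E{\mathbb{E}\,}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\title[Extremes of non-Gaussian log-correlated fields]{Critical chaos, freezing and the maximum of non-Gaussian log-correlated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an invariance principle for the multiplicative chaos of a sum of independent random fields. Under a Lyapunov condition, convergence of the chaos passes from the Gaussian field with the same covariance to the non-Gaussian one, for any inverse temperature and any normalization. For log-correlated fields this yields the critical chaos and the independence of the chaos from the approximation, two problems raised by Junnila. We also prove that the recentered maximum is tight. If the covariance is asymptotically scale invariant, the supercritical chaos freezes and the maximum converges to a Gumbel law shifted by the logarithm of the critical mass. For the series
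\[\sum_{k\ge1} k^{-1/2}\big(A_k\cos(2\pi kx)+B_k\sin(2\pi kx)\big)\]
with i.i.d.\ centered coefficients of variance one, these conclusions hold with the Gaussian normalizations if and only if $\E A_1^2\log_+|A_1|<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Kahane's multiplicative chaos \cite{Ka} gives a meaning to the measure $e^{\beta X(x)}\,dx$ when $X$ is a Gaussian field on $\R^d$ with covariance $\log\frac1{|x-y|}+O(1)$. There are three phases, separated by $\beta_c=\sqrt{2d}$. For $\beta<\beta_c$ the measure is non-trivial and does not depend on how $X$ is approximated \cite{Be,Sh}. At $\beta=\beta_c$ the same is true after an additional renormalization \cite{DRSV1,DRSV2,JS,JSW}. For $\beta>\beta_c$ the measure freezes: it converges in law to an atomic measure directed by the critical chaos \cite{MRV,BH1,BH2}. The critical chaos also governs the maximum of the field, which converges after centering to a randomly shifted Gumbel variable \cite{Ma,DRZ}.

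This picture is expected to hold far beyond Gaussian fields. At and above $\beta_c$, however, the known proofs use special features of each model. Examples are the tree structure of the branching random walk \cite{Ai}, the recursion behind the circular $\beta$-ensemble \cite{PZ}, and a coupling with a Gaussian field up to a continuous error, which exists for the sine-Gordon field \cite{BaHo} and for random Euler products \cite{SW,HKK}; see also \cite{GW}.

A general non-Gaussian theory was begun by Junnila \cite{Ju}, who constructed the subcritical chaos for log-correlated sums of independent fields. He asked whether this chaos is independent of the approximation, and whether a critical chaos can be constructed. For his main example, a random Fourier series whose coefficients have all exponential moments, Kim and Kriechbaum \cite{KK} and Basu Roy Chowdhury and Ganguly \cite{BG} coupled the subcritical chaos with an equivalent Gaussian chaos. Very recently Guo \cite{Gu} has studied critical measures for the closely related non-Gaussian holomorphic chaos, and we claim no priority for the existence of the critical measure in cases covered there. Junnila's two questions for the general class are listed as open in \cite{KK}. We know of no result on freezing or on the fluctuations of the maximum for this class, or even for the Fourier series with random signs.

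In this paper we treat all three phases and the maximum. Let $I\subset\R^d$ be a closed cube and let $X_1,X_2,\dots$ be independent, centered, continuous random fields on $I$. Put
\[S_n=\sum_{k\le n}X_k,\qquad K_n(x,y)=\E S_n(x)S_n(y).\]
We fix a positive non-decreasing sequence $t_n\to\infty$, where $e^{-t_n}$ is the length scale of $S_n$, and define
\[m_n=\beta_ct_n-\frac{3}{2\beta_c}\log t_n,\qquad \mu_{n,\beta}(dx)=c_\beta(t_n)e^{\beta S_n(x)}\,dx,\]
with the Gaussian normalizations
\[c_\beta(t)=\begin{cases}e^{-\beta^2t/2},&0<\beta<\beta_c,\\ \sqrt t\,e^{-dt},&\beta=\beta_c,\\ t^{3\beta/(2\beta_c)}e^{(d-\beta\beta_c)t},&\beta>\beta_c.\end{cases}\]
Note that $c_\beta(t_n)=e^{dt_n-\beta m_n}$ for $\beta>\beta_c$. We write $\mu(f)=\int f\,d\mu$, and measures on a compact set carry the weak topology.

We begin with the Fourier series. Here $I=[0,1]$, $\beta_c=\sqrt2$, and
\begin{equation}\label{eq:fourier}
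X_k(x)=\frac{A_k\cos(2\pi kx)+B_k\sin(2\pi kx)}{\sqrt k},\qquad t_n=\sum_{k\le n}\frac1k.
\end{equation}

\begin{theorem}\label{thm:fourier}
Let the variables $A_k,B_k$ in \eqref{eq:fourier} be i.i.d.\ with mean $0$ and variance $1$.
\begin{enumerate}[\upshape(a)]
\item Suppose that $\E A_1^2\log_+|A_1|<\infty$. For $\beta\le\beta_c$ the measures $\mu_{n,\beta}$ converge in probability to a measure $\mu_\beta$ which is almost surely non-atomic and of full support. Mollification gives the same limit, in the sense of Theorem~\ref{thm:logcor}(ii).

Moreover there are constants $C_\beta,C_*\in(0,\infty)$, independent of the law of $A_1$, such that for every bounded random variable $Y$ and all $f,h\in C(I)$ with $f\ge0$,
\begin{align}
\E\big[Ye^{-\mu_{n,\beta}(f)}\big]&\to\E\big[Y\exp\big(-C_\beta\,\mu_{\beta_c}(f^{\beta_c/\beta})\big)\big]\quad(\beta>\beta_c),\label{eq:freeze}\\
\E\big[Y\1_{\{\max_I(S_n+h)\le m_n\}}\big]&\to\E\big[Y\exp\big(-C_*\,\mu_{\beta_c}(e^{\beta_ch})\big)\big].\label{eq:max}
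\end{align}
\item Suppose that $\E A_1^2\log_+|A_1|=\infty$. Then, in probability, $\mu_{n,\beta}(I)\to0$ for every $\beta>0$ and $\max_IS_n-m_n\to-\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
For constant $h$, \eqref{eq:max} says that
\[\max_IS_n-\sqrt2\log n+\frac3{2\sqrt2}\log\log n\ \xrightarrow{\ \mathrm{law}\ }\ \frac{\mathcal G+\log\mu_{\sqrt2}(I)}{\sqrt2}+c,\]
where $\mathcal G$ is an independent standard Gumbel variable and $c$ is an absolute constant. For general $h$, the exponential in \eqref{eq:max} is the probability that a Poisson process with intensity $C_*\beta_ce^{-\beta_cy}\mu_{\beta_c}(dx)\,dy$ has no point above the graph of $-h$. Thus \eqref{eq:max} describes the positions of the high peaks as well as their heights. The limit in \eqref{eq:freeze} is, given the field, a purely atomic stable random measure of index $\beta_c/\beta$.
\end{remark}

Theorem~\ref{thm:fourier} cannot be proved by writing the series as its Gaussian version plus a continuous function. Indeed, if $A_k=\pm1$ and the $g_k$ are i.i.d.\ standard Gaussians, then $\sum(A_k-g_k)^2/k=\infty$ almost surely under every coupling. We use no coupling and compare Laplace functionals directly.

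The method applies to general sums of independent fields. Our basic assumption is a Lyapunov condition: for every $\lambda>0$,
\begin{equation}\tag{L}\label{L}
\sum_{k\ge1}\E\big[|X_k(x)|^3e^{\lambda|X_k(x)|}\big]\ \text{ converges uniformly on $I$ and is bounded.}
\end{equation}

\begin{definition}
Let $J\subset I$ be compact. An \emph{approximation} on $J$ is a sequence of fields
\[X^{(n)}=\sum_{k\ge1}X_k^{(n)},\qquad X_k^{(n)}(x)=a_{n,k}\int X_k(y)\,R_n(x,dy)\quad(x\in J),\]
with $\sum_k\E X^{(n)}_k(x)^2<\infty$. Here $|a_{n,k}|\le1$, $\lim_na_{n,k}=1$ for each $k$, and $R_n$ is a Markov kernel from $J$ to $I$ such that $R_n(x,\cdot)$ is supported within distance $r_n\to0$ of $x$.
\end{definition}

Partial sums are approximations. So are the mollifications $X^\eps=\sum_k\rho_\eps*X_k$ along any sequence $\eps\to0$, provided their variance is finite. Here $\rho$ is a smooth, radial, compactly supported probability density and $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$. Our invariance principle makes no assumption on the form of the covariance.

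\begin{theorem}\label{thm:invariance}
Assume \eqref{L}. Let $G_k$ be independent, centered, continuous Gaussian fields on $I$ such that $\sum_k|\E X_k(x)X_k(y)-\E G_k(x)G_k(y)|$ converges uniformly on $I^2$. Let $X^{(n)}$ be an approximation on $J$, and form $G^{(n)}$ from the $G_k$ in the same way. Let $\beta>0$ and let $\sigma_n$ be deterministic finite measures on $J$.

If $e^{\beta G^{(n)}}\sigma_n$ converges in probability to a measure $\mu^G$, then $e^{\beta X^{(n)}}\sigma_n$ converges in probability to a measure $\mu$. We have $\P(\mu(B)=0)=\P(\mu^G(B)=0)$ for every Borel set $B$, and $\mu$ is almost surely non-atomic if $\mu^G$ is. Two choices of the approximation and of $(\sigma_n)$ that give the same $\mu^G$ give the same $\mu$.
\end{theorem}

For log-correlated fields we use the following two conditions from \cite{Ju}. For all $n\ge1$ and $x,y\in I$,
\begin{gather}
\Big|K_n(x,y)-\min\Big(\log\frac1{|x-y|},t_n\Big)\Big|\le C,\tag{C}\label{C}\\
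\E|S_n(x)-S_n(y)|^r\le C_r\big(e^{t_n}|x-y|\big)^r\quad\text{for all }r\ge2.\tag{R}\label{R}
\end{gather}

\begin{theorem}\label{thm:logcor}
Assume \eqref{L}, \eqref{C} and \eqref{R}.
\begin{enumerate}[\upshape(i)]
\item The sequence $\max_IS_n-m_n$ is tight.
\item Let $\beta\le\beta_c$. Suppose that $K_n(x,y)\to\log\frac1{|x-y|}+g(x,y)$ locally uniformly off the diagonal, with $g$ continuous. If $\beta=\beta_c$, suppose also that $g\in H^s_{\mathrm{loc}}(I^\circ\times I^\circ)$ for some $s>d$. Put $q=0$ if $\beta<\beta_c$ and $q=\frac12$ if $\beta=\beta_c$. Then
\[t_n^q\,e^{\beta S_n(x)-\frac{\beta^2}2\E S_n(x)^2}dx\qquad\text{and}\qquad\Big(\log\frac1\eps\Big)^qe^{\beta X^\eps(x)-\frac{\beta^2}2\E X^\eps(x)^2}dx\]
converge in probability, vaguely on $I^\circ$, to the same measure, for every $\rho$. The limit is almost surely non-atomic and of full support.
\end{enumerate}
\end{theorem}

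\begin{remark}
Part (ii) answers Junnila's two questions under the assumptions on $g$ that are customary in the Gaussian theory. In \cite{Ju} the $X_k(x)$ have uniformly bounded exponential moments and the series $\sum_k(\E|X_k(x)|^{3+\eps})^{3/(3+\eps)}$ is bounded in $x$. By H\"older's inequality \eqref{L} follows if this series converges uniformly, as it does in all the examples of \cite{Ju}. Condition \eqref{C} is imposed there only near the diagonal, which suffices here too because Theorem~\ref{thm:logcor} can be applied to small cubes. Finally, \eqref{L} and Taylor's formula show that $\log\E e^{\beta S_n(x)}-\frac{\beta^2}2\E S_n(x)^2$ converges uniformly. Hence normalizing by $\E e^{\beta S_n(x)}$, as in \cite{Ju}, only changes the limit by a deterministic positive density.
\end{remark}

A limit law for the maximum needs information on the covariance up to $o(1)$ at microscopic distances. For a radial function $\kappa$ we write $\kappa(v)$ for its value at $|x|=v$.

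\begin{definition}
A \emph{seed} is a continuous, radial, positive definite function $\kappa$ on $\R^d$ such that $\kappa(x)=1+O(|x|^2)$ and the improper integral $\int_1^\infty\kappa(v)\frac{dv}v$ converges. The sequence $(X_k)$ is \emph{asymptotically scale invariant} with seed $\kappa$ if
\begin{equation}\tag{S}\label{S}
\lim_{m\to\infty}\sup_{n>m}\sup_{x,y\in I}\Big|K_n(x,y)-K_m(x,y)-\int_{t_m}^{t_n}\kappa(e^u(x-y))\,du\Big|=0.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Assume \eqref{L}, \eqref{R} and \eqref{S}. Then $\mu_{n,\beta_c}$ converges in probability to a measure $\mu_{\beta_c}$ which is almost surely non-atomic and of full support, and \eqref{eq:freeze} and \eqref{eq:max} hold. The constant $C_\beta\in(0,\infty)$ depends only on $d$, $\kappa$ and $\beta$, and $C_*\in(0,\infty)$ depends only on $d$ and $\kappa$.
\end{theorem}

No independence or mixing in space is assumed in any of these theorems.

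The general theorems are proved in Section 2, along the following lines. Lemma~\ref{lem:comparison} bounds the change in $\E\exp(-\int e^U d\sigma)$ when a sum $U$ of independent fields is replaced by a Gaussian field. The bound does not involve $\sigma$, so it survives every renormalization. It is not small for the whole field, but it becomes small after conditioning on the first $m$ summands. Applied to two approximations at once, it transfers convergence in probability. Applied at two temperatures, it transfers the Gaussian freezing theorem and identifies the directing measure. The maximum is reached by letting $\beta\to\infty$. This requires excluding narrow high peaks, which we do by applying the same lemma to a field indexed by pairs of points.

Lemma~\ref{lem:comparison} is an instance of Lindeberg's method, which was used for free energies of spin glasses and for smoothed maxima by Carmona and Hu \cite{CH} and Chatterjee \cite{Ch}. The idea of randomizing the replacements so as to keep a supremum outside the Lyapunov sum appears in Deng and Zhang \cite{DZ}. The Gaussian theorems that we need are quoted, not reproved.

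Section 3 contains the proof of Theorem~\ref{thm:fourier}, an application to the second model of \cite{Ju}, and some open questions.

\section{Proofs of Theorems~\ref{thm:invariance}, \ref{thm:logcor} and \ref{thm:main}}

\noindent Let $\varphi(u)=|u|^3e^{3|u|}$. This function is even and convex. Put
\[\F_m=\sigma(X_1,\dots,X_m),\qquad \delta_m(\beta)=\sup_{x\in I}\sum_{k>m}\E\varphi(\beta X_k(x)).\]
By \eqref{L}, $\delta_m(\beta)\to0$ as $m\to\infty$ for every $\beta$. Subscripts such as $\le m$ and $>m$ restrict a sum over $k$. All fields are taken to be jointly measurable, and auxiliary Gaussian fields are independent of the $X_k$.

\begin{lemma}\label{lem:comparison}
Let $(T,\sigma)$ be a finite measure space. Let $U=\sum_kU_k$ be a finite or infinite sum of independent centered fields on $T$ with $\sum_k\E U_k(x)^2<\infty$, and let $\Gamma$ be a centered Gaussian field on $T$. Put
\[L=\sup_{x\in T}\sum_k\E\varphi(U_k(x)),\qquad D=\sup_{x,y\in T}|\E U(x)U(y)-\E\Gamma(x)\Gamma(y)|.\]
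Then, with an absolute constant $C_0$,
\[\Big|\E\exp\Big(-\int e^{U}d\sigma\Big)-\E\exp\Big(-\int e^{\Gamma}d\sigma\Big)\Big|\le C_0(L+D).\]
\end{lemma}

\begin{proof}
We may assume that $L\le1$ and $\sigma\ne0$. Replace $\sigma$ by $\sigma(T)$ times the empirical measure of $N$ independent points with law $\sigma/\sigma(T)$. By the law of large numbers and bounded convergence, it suffices to treat finite $T$. By $L^2$ convergence we may then assume that there are finitely many summands. All implicit constants below are absolute.

For $u\in\R^T$ let
\[Z(u)=\int e^u\,d\sigma,\qquad F(u)=e^{-Z(u)},\qquad \nu_u=\frac{e^u\sigma}{Z(u)}.\]
Fix $u,v\in\R^T$ and write $Z=Z(u)$, $\nu=\nu_u$ and $w=\nu(e^v)$. Then
\[F(u+v)=e^{-Zw}=e^{-Z}\Big(1-Z(w-1)+\frac{Z^2}2(w-1)^2\Big)+O(|w-1|^3).\]
For $w\ge\frac12$ this is Taylor's formula, since $Z^3e^{-Z/2}$ is bounded. For $w<\frac12$ it holds because every term is bounded. By Jensen's inequality,
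\begin{gather*}
|w-1-\nu(v)-\tfrac12\nu(v^2)|\le\nu(\varphi(v)),\qquad|w-1|^3\le\nu(\varphi(v)),\\
|(w-1)^2-\nu(v)^2|\le\nu(v^2e^{|v|})\,\nu(|v|e^{|v|})\le\nu(\varphi(v)).
\end{gather*}
Hence
\begin{equation}\label{eq:taylor}
F(u+v)=P_u(v)+O\big(\nu_u(\varphi(v))\big),
\end{equation}
where $P_u$ is a polynomial of degree at most two.

Let $g_k$ be independent centered Gaussian vectors with the covariances of the $U_k$, and let $e_k(x)=\E\varphi(U_k(x))\le1$. Since $(\E U_k(x)^2)^{3/2}\le e_k(x)$, we have $\E\varphi(g_k(x))\le Ce_k(x)$. So \eqref{eq:taylor} gives
\begin{equation}\label{eq:onestep}
|\E F(u+U_k)-\E F(u+g_k)|\le C\nu_u(e_k).
\end{equation}
Let $V$ be either $U_k$ or $g_k$. Then $\E e^{V(y)}\le4$ for all $y$, and two applications of Jensen's inequality give
\begin{equation}\label{eq:cavity}
\E\nu_{u+V}(\{x\})\ge\nu_u(\{x\})\exp\big(\E V(x)-\E\log\nu_u(e^V)\big)\ge\tfrac14\nu_u(\{x\}).
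\end{equation}

For $s\in[0,1]$ let $V_k$ equal $U_k$ with probability $s$ and $g_k$ otherwise, the choices being independent of everything else. Put $\Sigma=\sum_kV_k$, $\Sigma_k=\Sigma-V_k$ and $\Phi(s)=\E F(\Sigma)$. Then $\Phi$ is a polynomial and
\[\Phi'(s)=\sum_k\E\big[F(\Sigma_k+U_k)-F(\Sigma_k+g_k)\big].\]
Conditioning on $\Sigma_k$ and using \eqref{eq:onestep} and \eqref{eq:cavity}, we get
\[|\Phi'(s)|\le C\sum_k\E\nu_{\Sigma_k}(e_k)\le4C\,\E\nu_\Sigma\Big(\sum_ke_k\Big)\le4CL.\]
Thus $|\E F(U)-\E F(\sum g_k)|\le4CL$. Finally $\sum_{x,y}|\partial_x\partial_yF|\le(Z+Z^2)e^{-Z}\le1$, so the Gaussian interpolation formula gives $|\E F(\sum g_k)-\E F(\Gamma)|\le D/2$.
\end{proof}

Our first main estimate turns this comparison of laws into convergence in probability. The Gaussian model for the tail of the series is allowed to depend on where the tail begins.

\begin{proposition}\label{prop:transfer}
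Assume \eqref{L}. Let $X^{(n)}$ be an approximation on $J$, let $\sigma_n$ be deterministic finite measures on $J$, and put $\mu_n=e^{\beta X^{(n)}}\sigma_n$. For each $m$ let $(\Gamma_{m,n})_{n>m}$ be jointly Gaussian centered fields on $J$ such that $e^{\beta\Gamma_{m,n}}\sigma_n$ converges in probability to a finite measure $\tau_m$. Suppose that, as $m\to\infty$,
\[\eta_m:=\sup_{n,n'>m}\sup_{x,y\in J}\big|\E X^{(n)}_{>m}(x)X^{(n')}_{>m}(y)-\E\Gamma_{m,n}(x)\Gamma_{m,n'}(y)\big|\to0.\]
Put $\eps_m=C_0(\delta_m(\beta)+\beta^2\eta_m)$ and $\Lambda_m(f)=\E e^{-\tau_m(f)}$. Then $\mu_n$ converges in probability to a finite measure $\mu$, and for every continuous $f\ge0$,
\begin{equation}\label{eq:conditional}
\big|\E[e^{-\mu(f)}\mid\F_m]-\Lambda_m(fe^{\beta S_m})\big|\le\eps_m\quad\text{almost surely.}
\end{equation}
Moreover $\P(\tau_m(B)=0)\to\P(\mu(B)=0)$ for every Borel set $B$, and $\mu$ is almost surely non-atomic if every $\tau_m$ is.
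\end{proposition}

\begin{proof}
Almost surely $X^{(n)}_{\le m}\to S_m$ uniformly on $J$. Therefore
\[\mu_n^m:=e^{\beta X^{(n)}_{\le m}+\beta\Gamma_{m,n}}\sigma_n\longrightarrow\mu^m:=e^{\beta S_m}\tau_m\quad\text{in probability.}\]
Let $f,f'\ge0$ be continuous and $n,n'>m$. We condition on $\F_m$ and apply Lemma~\ref{lem:comparison} on the disjoint union of two copies of $J$. On the first copy we take $U_k=\beta X_k^{(n)}$ for $k>m$, $\Gamma=\beta\Gamma_{m,n}$ and $\sigma=fe^{\beta X^{(n)}_{\le m}}\sigma_n$. On the second we use $n'$ and $f'$ instead. Convexity of $\varphi$ gives $L\le\delta_m(\beta)$, so
\begin{equation}\label{eq:twocopies}
\big|\E[e^{-\mu_n(f)-\mu_{n'}(f')}\mid\F_m]-\E[e^{-\mu^m_n(f)-\mu^m_{n'}(f')}\mid\F_m]\big|\le\eps_m.
\end{equation}
Expanding the square, we obtain
\[\E\big(e^{-\mu_n(f)}-e^{-\mu_{n'}(f)}\big)^2\le\E\big(e^{-\mu^m_n(f)}-e^{-\mu^m_{n'}(f)}\big)^2+4\eps_m.\]
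Let $n,n'\to\infty$ and then $m\to\infty$. It follows that $\mu_n(f)$ converges in probability in $[0,\infty]$. The limit is finite, as one sees by letting $\lambda\to0$ and then $m\to\infty$ in
\[\lim_n\E e^{-\lambda\mu_n(f)}\ge\E e^{-\lambda\mu^m(f)}-\eps_m.\]
Since $C(J)$ is separable, $\mu_n$ converges in probability to a finite measure $\mu$. Passing to the limit in \eqref{eq:twocopies} with $f'=0$ gives \eqref{eq:conditional}, and hence
\begin{equation}\label{eq:unconditional}
|\E e^{-\mu(f)}-\E e^{-\mu^m(f)}|\le\eps_m.
\end{equation}
This extends to bounded Borel $f\ge0$. Indeed, such an $f$ is a bounded limit of continuous functions almost everywhere for the finite measure $\E[(\mu+\mu^m)/(1+\mu(J)+\mu^m(J))]$. Taking $f=\lambda\1_B$ and $\lambda\to\infty$ proves the claim about $\P(\mu(B)=0)$.

For the last claim, partition $J$ into finitely many Borel sets $B_i$. Take $f=\sum\omega_i\1_{B_i}$, with the $\omega_i$ independent and uniform on $\{0,2\}$. The average of $e^{-\mu(f)}$ over the $\omega_i$ is
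\[e^{-\mu(J)}\prod_i\cosh\mu(B_i)\ge e^{-\mu(J)}\cosh a,\]
where $a=\max_x\mu(\{x\})$. If $\mu^m$ has no atoms, the corresponding average for $\mu^m$ tends to $e^{-\mu^m(J)}$ as the mesh tends to $0$, because $\cosh z\le e^{z^2/2}$. Using \eqref{eq:unconditional} twice, we get $\E[e^{-\mu(J)}(\cosh a-1)]\le2\eps_m$ for all $m$. Thus $a=0$ almost surely.
\end{proof}

Our second main estimate shows that high peaks of $S_n$ have width of order $e^{-t_n}$. For large $n$, divide $I$ into congruent closed cubes with side length between $\frac12e^{-t_n}$ and $e^{-t_n}$. We call them \emph{cells}. Under \eqref{R}, centered Gaussian fields with the covariances of the $X_k$ have continuous versions by Kolmogorov's criterion.

\begin{proposition}\label{prop:regularity}
Assume \eqref{L}, \eqref{R} and
\begin{equation}\label{eq:variance}
K_n(x,x)-K_m(x,x)\le t_n-t_m+C\qquad(m\le n,\ x\in I).
\end{equation}
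Let $G_k$ be independent centered Gaussian fields with the covariances of the $X_k$. Let $\beta>0$ and $z_n\in\R$ be such that $e^{dt_n}\int_Ie^{\beta(G_{\le n}-z_n)}dx$ is tight. Put $p=4d$ and $u_n=e^{\beta(S_n-z_n)/p}$. Then there is a tight sequence $\Theta_n$ such that
\[u_n(x)\le\Theta_n,\qquad|u_n(x)-u_n(y)|\le\Theta_n\big(e^{t_n}|x-y|\big)^{1/2}\]
whenever $x$ and $y$ lie in a common cell. In particular $(\max_IS_n-z_n)_+$ is tight.
\end{proposition}

\begin{proof}
Let $T_n$ be the set of pairs $x\neq y$ that lie in a common cell, with the measure $\sigma_n=e^{2dt_n-\beta z_n}dx\,dy$. For $k\le n$ define on $T_n$
\[\xi_k(x,y)=\frac{X_k(x)-X_k(y)}{e^{t_n}|x-y|},\qquad\xi=\sum_{k\le n}\xi_k,\]
and put
\[\Xi_n=\int_{T_n}e^{\beta S_n(x)}\big(1+|\xi(x,y)|\big)^p\,d\sigma_n.\]
On the unit cube the Sobolev embedding $W^{3/4,p}\subset C^{1/2}$ \cite[Theorem 8.2]{DPV} reads
\[\|u\|_{C^{1/2}}^p\le C\int|u|^p\,dx+C\iint\frac{|u(x)-u(y)|^p}{|x-y|^p}\,dx\,dy,\]
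since $d+3p/4=p$. We rescale it to a cell and use
\[|u_n(x)-u_n(y)|^p\le C|S_n(x)-S_n(y)|^p\big(u_n(x)^p+u_n(y)^p\big).\]
This gives the asserted inequalities with $\Theta_n=C\Xi_n^{1/p}$. It remains to prove that $\Xi_n$ is tight.

By \eqref{R} and the lower bound in Rosenthal's inequality \cite{Ro}, uniformly on $T_n$,
\begin{equation}\label{eq:xi}
\sum_{k\le n}\E|\xi_k|^r\le C_r\quad(r\ge2),\qquad\sum_{k\le j}\E\xi_k^2\le Ce^{-2(t_n-t_j)}\quad(j\le n).
\end{equation}
We bound the polynomial weight in $\Xi_n$ by exponentials of independent sums. Fix $\theta\in(0,1)$ and $m<n$. The constants below do not depend on $\theta$, $m$ or $n$. Define
\[V_k^\pm=\begin{cases}\pm\theta\xi_k,&\theta|\xi_k|\le1,\\ p\log(1+\theta|\xi_k|),&\theta|\xi_k|>1.\end{cases}\]
The inequalities $1+|a+b|\le(1+|a|)(1+|b|)$ and $(1+|a|)^p\le C(e^a+e^{-a})$ give
\[(1+|\xi|)^p\le\theta^{-p}(1+\theta|\xi|)^p\le C\theta^{-p}\big(e^{\sum V_k^+}+e^{\sum V_k^-}\big).\]
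Since $\xi_k$ is centered, we also have
\begin{equation}\label{eq:V}
|V_k^\pm|\le p\theta|\xi_k|,\quad e^{|V_k^\pm|}\le e(1+|\xi_k|)^p,\quad|\E V_k^\pm|\le(p+1)\theta^2\E\xi_k^2.
\end{equation}
For $k\le n$ set
\[U_k^\pm(x,y)=\beta\1_{\{k>m\}}X_k(x)+V_k^\pm(x,y)-\E V_k^\pm(x,y).\]
For each sign these are independent centered fields on $T_n$. Their sums $U^\pm$ satisfy
\begin{equation}\label{eq:Xi}
\Xi_n\le C\theta^{-p}e^{\beta\|S_m\|_\infty}\sum_\pm\int_{T_n}e^{U^\pm}d\sigma_n.
\end{equation}

We compare $U^\pm$ with $\Gamma(x,y)=\beta\sum_{m<k\le n}G_k(x)$ by Lemma~\ref{lem:comparison}. From $\varphi(a+b+c)\le\varphi(3a)+\varphi(3b)+\varphi(3c)$, \eqref{eq:xi} and \eqref{eq:V} we get
\[L\le\delta_m(3\beta)+C\theta^3.\]
To bound $D$, note first that $\sum_k|\Cov(V_k^\pm(x,y),V_k^\pm(x',y'))|\le C\theta^2$. For the cross terms consider the blocks
\[N_j=\{k\le n:\ j\le t_n-t_k<j+1\},\qquad j\ge0.\]
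By \eqref{eq:variance} and \eqref{L} we have $\sum_{k\in N_j}\E X_k(x')^2\le C$. By \eqref{eq:xi} we have $\sum_{k\in N_j}\E\xi_k^2\le Ce^{-2j}$. The Cauchy--Schwarz inequality in each block now gives
\[\sum_{k\le n}|\Cov(X_k(x'),V_k^\pm(x,y))|\le C\theta\sum_{j\ge0}e^{-j}.\]
Hence $D\le C\theta$, and for every $\lambda>0$,
\[\Big|\E\exp\Big(-\lambda\int e^{U^\pm}d\sigma_n\Big)-\E\exp\Big(-\lambda\int e^\Gamma d\sigma_n\Big)\Big|\le C(\delta_m(3\beta)+\theta).\]
The Gaussian integral is at most $e^{\beta\|G_{\le m}\|_\infty}e^{dt_n}\int_Ie^{\beta(G_{\le n}-z_n)}dx$, which is tight in $n$. Since $\P(Z>1/\lambda)\le2\E[1-e^{-\lambda Z}]$ for $Z\ge0$, we conclude from \eqref{eq:Xi} that
\[\lim_{A\to\infty}\limsup_{n\to\infty}\P(\Xi_n>A)\le C(\delta_m(3\beta)+\theta).\]
Now let $m\to\infty$ and $\theta\to0$.
\end{proof}

We next state the three results on Gaussian fields that we use.

\smallskip
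\noindent\textbf{(G1)} \cite{Be,Sh,JSW,Po}. Let $G$ be a centered Gaussian field on $I^\circ$ with covariance $\log\frac1{|x-y|}+g$, where $\beta$, $g$ and $q$ are as in Theorem~\ref{thm:logcor}(ii), and let $G^\eps=\rho_\eps*G$. Then $(\log\frac1\eps)^qe^{\beta G^\eps-\frac{\beta^2}2\E(G^\eps)^2}dx$ converges vaguely in probability. The limit is almost surely non-atomic and of full support.

\smallskip
\noindent\textbf{(G2)} \cite[Theorem 1.1]{JS}. Let $\Gamma_n,\Gamma_n'$ be centered Gaussian fields with H\"older continuous covariances on a closed cube, and let $\sigma_n$ be finite measures. Suppose that the difference of the covariances is bounded uniformly in $n$ and tends to $0$ uniformly on $\{|x-y|>\delta\}$ for each $\delta>0$. If $e^{\Gamma_n'-\frac12\E(\Gamma_n')^2}\sigma_n$ converges in law to an almost surely non-atomic measure, then $e^{\Gamma_n-\frac12\E\Gamma_n^2}\sigma_n$ converges in law to the same limit.

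\smallskip
\noindent\textbf{(G3)} Let $\kappa$ be a smooth compactly supported seed, and let $W$ be the centered Gaussian field with
\[\E W_t(x)W_{t'}(y)=\int_0^{t\wedge t'}\kappa(e^u(x-y))\,du.\]
Then $c_{\beta_c}(t)e^{\beta_cW_t}dx$ converges vaguely in probability to a measure $\M$ on $\R^d$, which is almost surely non-atomic and of full support \cite{DRSV1,DRSV2,Po}. For $\beta>\beta_c$ there is $C(\beta,\kappa)\in(0,\infty)$ such that for all non-negative $f\in C_c(\R^d)$,
\[\lim_{t\to\infty}\E\exp\Big(-c_\beta(t)\int fe^{\beta W_t}dx\Big)=\E\exp\big(-C(\beta,\kappa)\M(f^{\beta_c/\beta})\big).\]
This is the freezing theorem of Madaule, Rhodes and Vargas \cite[Theorem 2.2]{MRV}. They assume $\kappa\ge0$; for seeds of either sign see Bertacco and Hairer \cite[Section 2.2]{BH1}. The size of the support of $\kappa$ is immaterial, by a dilation of space.

\smallskip
We need (G3) for $W_t-W_s$ on the cube $I$, with $s$ fixed. The critical chaos of this field is $\M_s=e^{-\beta_cW_s}\M$. By stationarity $\M$ almost surely gives no mass to a fixed hyperplane, so we may restrict all measures to $I$. The field $W_t-W_s$ has the law of $W_{t-s}(e^s\,\cdot)$, and
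\[e^{-ds}c_\beta(t)/c_\beta(t-s)\to e^{-\beta\beta_cs}\qquad(\beta\ge\beta_c).\]
In particular $\M_s(f)$ has the law of $e^{-\beta_c^2s}\M(f(e^{-s}\,\cdot))$. The same change of variables for $\beta>\beta_c$ gives, for non-negative $f\in C(I)$,
\begin{equation}\label{eq:G3}
\lim_{t\to\infty}\E\exp\Big(-c_\beta(t)\int_Ife^{\beta(W_t-W_s)}dx\Big)=\E\exp\Big(-C(\beta,\kappa)\int_If^{\beta_c/\beta}d\M_s\Big).
\end{equation}

General seeds are reduced to those of (G3) by the next lemma. Similar reductions of long-range kernels appear in \cite{MRV,BH2}.

\begin{lemma}\label{lem:seed}
For every seed $\kappa$ there are smooth compactly supported seeds $\kappa_m$ such that
\[\lim_{m\to\infty}\sup_{0<a<b}\Big|\int_a^b(\kappa(v)-\kappa_m(v))\frac{dv}v\Big|=0.\]
\end{lemma}

\begin{proof}
Fix a smooth compactly supported seed $w\ge0$, for example a normalized convolution square of a radial bump function. Then $\kappa^R=\kappa\,w(\cdot/R)$ is a compactly supported seed. Over subintervals of $(0,A]$ the integral of $(\kappa-\kappa^R)\frac{dv}v$ is $O(A^2/R^2)$. The supremum and the total variation of $v\mapsto1-w(v/R)$ do not depend on $R$. Hence, by integration by parts, the integral over subintervals of $[A,\infty)$ is at most $C\sup_{a\ge A}|\int_a^\infty\kappa(v)\frac{dv}v|$. Choosing first $A$ and then $R$ large, we may assume that $\kappa$ has compact support.

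Now let $w_\eps$ be the probability density proportional to $w(\cdot/\eps)$. Since $0\le\widehat{w_\eps}\le1$, the spectral representation of $\kappa$ gives
\[0\le(\kappa*w_\eps)(0)-(\kappa*w_\eps)(x)\le1-\kappa(x)\le C|x|^2.\]
The functions $\kappa*w_\eps/(\kappa*w_\eps)(0)$ are smooth seeds, supported in a fixed ball, and they converge to $\kappa$ pointwise. By dominated convergence their difference from $\kappa$ tends to $0$ in $L^1(dv/v)$.
\end{proof}

For any seed, the integrals of $(\kappa(v)-\1_{\{v\le1\}})\frac{dv}v$ over intervals are uniformly bounded. So $W_{t_n}$ satisfies \eqref{C}, and under \eqref{L} condition \eqref{S} implies \eqref{C}. We can now prove the three general theorems.

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Apply Proposition~\ref{prop:transfer} with $\Gamma_{m,n}=G^{(n)}_{>m}$. Since $G^{(n)}_{\le m}\to G_{\le m}$ uniformly, we have $\tau_m=e^{-\beta G_{\le m}}\mu^G$. Also
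\[\eta_m\le\sup_{x,y\in I}\sum_{k>m}|\E X_k(x)X_k(y)-\E G_k(x)G_k(y)|\to0.\]
This gives everything except the last assertion. For that, interlace the two sequences. The result is again an approximation, its Gaussian measures converge in probability, and hence so do the non-Gaussian ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logcor}]
Let the $G_k$ be independent centered Gaussian fields with the covariances of the $X_k$.

(i) Let $\beta>\beta_c$ and let $W$ be any field as in (G3). Put $Z_n=\mu_{n,\beta}(I)$, and let $Z_n^G$ and $Z_n^W$ be the same quantity for $G_{\le n}$ and $W_{t_n}$. By \eqref{eq:G3}, $\log Z_n^W$ is tight. The covariances of $G_{\le n}$ and $W_{t_n}$ differ by at most a constant. Let $N$ be an independent centered Gaussian variable whose variance is this constant. Kahane's convexity inequality \cite{Ka} gives $c>0$ such that for all $\lambda>0$,
\[\E e^{-\lambda Z_n^G}\le\E\exp(-c\lambda e^{\beta N}Z_n^W),\qquad\E e^{-\lambda Z_n^W}\le\E\exp(-c\lambda e^{\beta N}Z_n^G).\]
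Letting $\lambda\to\infty$ in the first inequality and $\lambda\to0$ in the second shows that $\log Z_n^G$ is tight.

Removing the first $m$ summands changes $\log Z_n$ and $\log Z_n^G$ by at most $\beta\|S_m\|_\infty$ and $\beta\|G_{\le m}\|_\infty$. After this removal the two Laplace transforms differ by at most $C_0\delta_m(\beta)$, uniformly in $\lambda$ and $n$, by Lemma~\ref{lem:comparison}. As $m$ is arbitrary, $\log\mu_{n,\beta}(I)$ is tight for every $\beta>\beta_c$. Since
\[\max_IS_n-m_n\ge\log\mu_{n,\beta+1}(I)-\log\mu_{n,\beta}(I),\]
the recentered maximum is tight from below. It is tight from above by Proposition~\ref{prop:regularity} with $z_n=m_n$.

(ii) By \eqref{C} and dominated convergence, $G=\sum G_k$ is a Gaussian distribution with covariance $\log\frac1{|x-y|}+g$, and $X^\eps$ has finite variance. Let $\mu^G$ be the chaos of $G$ from (G1). Fix a closed cube $J\subset I^\circ$ and a continuous $\chi\ge0$ supported in $J$. Let $\nu_n$ and $\nu_n'$ be $\chi$ times the two measures in the statement, formed from the $G_k$, with $\eps=e^{-t_n}$. Put $\nu=\chi\mu^G$. Then $\nu_n'\to\nu$ in probability. The covariances of both underlying fields satisfy \eqref{C} on $J$ and have the same locally uniform limit off the diagonal. So (G2) gives $\nu_n\to\nu$ in law.

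We upgrade this to convergence in probability by a Cameron--Martin argument in the spirit of \cite{Sh}. Let $\zeta$ be a finite linear combination of variables $G_k(y)$ and put $h(x)=\sum_k\E\zeta G_k(x)$, a finite sum. For continuous $f\ge0$ and large $n$,
\[\E\big[e^{\zeta-\frac12\E\zeta^2}e^{-\nu_n(f)}\big]=\E e^{-\nu_n(fe^{\beta h})}\longrightarrow\E e^{-\nu(fe^{\beta h})}.\]
The same computation for $\nu_n'$, with $\rho_\eps*h$ in place of $h$, identifies the right-hand side as $\E[e^{\zeta-\frac12\E\zeta^2}e^{-\nu(f)}]$. The variables $e^\zeta$ span a dense subspace of $L^2(\sigma(G_1,G_2,\dots))$, so $e^{-\nu_n(f)}\to e^{-\nu(f)}$ weakly in $L^2$. The norms converge because of the convergence in law. Hence the convergence is strong, and $\nu_n\to\nu$ in probability.

Theorem~\ref{thm:invariance}, applied to the partial sums and to the mollifications along an arbitrary sequence $\eps\to0$, now gives the claim for the measures multiplied by $\chi$. Since $J$ and $\chi$ are arbitrary, (ii) follows.
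\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The critical chaos.} Choose $\kappa_m$ by Lemma~\ref{lem:seed}, depending only on $\kappa$. Let $W^m$ be the field of (G3) with seed $\kappa_m$, and put $\Gamma_{m,n}=W^m_{t_n}-W^m_{t_m}$. We apply Proposition~\ref{prop:transfer} to the partial sums, with $J=I$, $\beta=\beta_c$ and $\sigma_n=c_{\beta_c}(t_n)\,dx$. By \eqref{S} and Lemma~\ref{lem:seed} we have $\eta_m\to0$. The measure $\tau_m$ is the restriction to $I$ of the measure $\M_{t_m}$ of $W^m$. So $\mu_{n,\beta_c}$ converges in probability to a non-atomic measure $\mu=\mu_{\beta_c}$ of full support, and \eqref{eq:conditional} holds with $\beta=\beta_c$.

\emph{Freezing.} Fix $\beta>\beta_c$ and write $\alpha=\beta_c/\beta$ and $\gamma_m=C(\beta,\kappa_m)$. By Lemma~\ref{lem:comparison}, $\E[e^{-\mu_{n,\beta}(f)}\mid\F_m]$ is within $C_0(\delta_m(\beta)+\beta^2\eta_m)$ of
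\[\E\Big[\exp\Big(-c_\beta(t_n)\int_Ife^{\beta S_m}e^{\beta\Gamma_{m,n}}dx\Big)\Bigm|\F_m\Big].\]
By \eqref{eq:G3} this converges almost surely to $\Lambda_m(\gamma_mf^\alpha e^{\beta_cS_m})$. The factor $e^{\beta S_m}$ has become $e^{\beta_cS_m}$, so \eqref{eq:conditional} applies with the test function $\gamma_mf^\alpha$. We obtain numbers $\eps_m'\to0$, independent of $f$, such that
\begin{equation}\label{eq:almost}
\limsup_{n\to\infty}\big|\E[Ye^{-\mu_{n,\beta}(f)}]-\E[Ye^{-\gamma_m\mu(f^\alpha)}]\big|\le\eps_m'
\end{equation}
for all $\F_m$-measurable $Y$ with $|Y|\le1$.

Let $\psi(\lambda)=\E e^{-\lambda\mu(I)}$, which is continuous and strictly decreasing. Using \eqref{eq:almost} for both $m$ and $m'$, with $Y=1$ and $f=\gamma_m^{-1/\alpha}$, gives
\[|\psi(1)-\psi(\gamma_{m'}/\gamma_m)|\le\eps_m'+\eps_{m'}'.\]
So $\log\gamma_m$ is a Cauchy sequence, and $\gamma_m\to C_\beta\in(0,\infty)$. This limit depends only on $d$, $\kappa$ and $\beta$. Letting $m\to\infty$ in \eqref{eq:almost} proves \eqref{eq:freeze} when $Y$ is measurable for some $\F_{m_0}$. A general $Y$ may be replaced by $\E[Y\mid X_1,X_2,\dots]$, which is the $L^1$ limit of $\E[Y\mid\F_{m_0}]$.

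\emph{The maximum.} Fix $h\in C(I)$, $\beta_0>\beta_c$ and $\eps>0$. For $\beta\ge\beta_0$ put
\[M_n=\max_I(S_n+h)-m_n,\qquad Z_{n,\beta}=\mu_{n,\beta}(e^{\beta h})=e^{dt_n}\int_Ie^{\beta(S_n+h-m_n)}dx.\]
If $M_n\le0$, then $Z_{n,\beta}\le Z_{n,\beta_0}$, and the latter is tight. Therefore
\begin{equation}\label{eq:below}
\lim_{\beta\to\infty}\limsup_{n\to\infty}\E\big[\1_{\{M_n\le0\}}\big(1-\exp(-e^{-\beta\eps}Z_{n,\beta})\big)\big]=0.
\end{equation}
As in the proof of Theorem~\ref{thm:logcor}(i), Proposition~\ref{prop:regularity} applies with $\beta_0$ and $z_n=m_n$. Suppose that $M_n>0$ and $\Theta_n\le A$, and let $x_*$ maximize $S_n+h$. Then $u_n(x_*)\ge e^{-\beta_0\|h\|_\infty/p}$. By the H\"older bound on $u_n$ and the uniform continuity of $h$, there is a deterministic $r>0$, independent of $n$ and $\beta$, such that $S_n+h-m_n\ge-\eps/2$ at all points of a cell containing $x_*$ that lie within distance $re^{-t_n}$ of $x_*$. Hence $Z_{n,\beta}\ge ce^{-\beta\eps/2}$, with $c>0$ independent of $n$ and $\beta$. Since $\Theta_n$ is tight,
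\begin{equation}\label{eq:above}
\lim_{\beta\to\infty}\limsup_{n\to\infty}\E\big[\1_{\{M_n>0\}}\exp(-e^{\beta\eps}Z_{n,\beta})\big]=0.
\end{equation}

By linearity we may assume that $0\le Y\le1$. The function
\[\Psi(c)=\E\big[Y\exp(-c\,\mu(e^{\beta_ch}))\big]\]
is continuous on $[0,\infty]$. Combining \eqref{eq:below} and \eqref{eq:above} with \eqref{eq:freeze} for $f=e^{\beta(h\pm\eps)}$, we find that as $\beta\to\infty$,
\begin{align*}
\Psi(C_\beta e^{\beta_c\eps})-o(1)&\le\liminf_n\E[Y\1_{\{M_n\le0\}}]\\
&\le\limsup_n\E[Y\1_{\{M_n\le0\}}]\le\Psi(C_\beta e^{-\beta_c\eps})+o(1).
\end{align*}
Define $C_*=\limsup_{\beta\to\infty}C_\beta\in[0,\infty]$, which depends only on $d$ and $\kappa$. Let $\beta\to\infty$ along a sequence that attains this upper limit, and then let $\eps\to0$. This gives \eqref{eq:max}. If $C_*$ were $0$ or $\infty$, then \eqref{eq:max} for constant $h$ would contradict Theorem~\ref{thm:logcor}(i).
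\end{proof}

\section{Examples}

We apply the general theorems to the two models of \cite{Ju} and then list what remains open.

\subsection{Random Fourier series}

The coefficients in Theorem~\ref{thm:fourier} need not have a third moment, so we first truncate them. The logarithmic moment decides whether the variance lost in the truncation is finite.

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
Let
\[\tilde A_k=A_k\1_{\{A_k^2\le k\}}-\E A_k\1_{\{A_k^2\le k\}},\qquad v_k=\E\tilde A_k^2\le1,\]
and define $\tilde B_k$ in the same way. A tilde marks objects built from these coefficients. We have
\[\sum_kk^{-1/2}\E|A_k-\tilde A_k|\le2\,\E\Big[|A_1|\sum_{k<A_1^2}k^{-1/2}\Big]\le4.\]
So almost surely $H_n=S_n-\tilde S_n$ converges uniformly to a continuous function $H$.

The fields $\tilde X_k$ are bounded by $4$, and
\[\sum_k\E\|\tilde X_k\|_\infty^3\le C\,\E\Big[|A_1|^3\sum_{k\ge\max(1,A_1^2)}k^{-3/2}\Big]\le C.\]
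Thus they satisfy \eqref{L}. For $r\ge2$ we have $\E|\tilde A_k|^r\le(2\sqrt k)^{r-2}$, so
\[\sum_{k\le n}\E|\tilde X_k(x)-\tilde X_k(y)|^r\le C_r|x-y|^r\sum_{k\le n}k^{r-1}\le C_r(n|x-y|)^r.\]
Rosenthal's inequality now gives \eqref{R}. The covariance of $\tilde X_k$ is $v_kk^{-1}\cos(2\pi k(x-y))$, so \eqref{eq:variance} holds too. Finally
\[1-v_k=\E A_1^2\1_{\{A_1^2>k\}}+\big(\E A_1\1_{\{A_1^2>k\}}\big)^2,\]
and the last term is at most $1/k$. Hence
\begin{equation}\label{eq:deficit}
s_n:=\sum_{k\le n}\frac{1-v_k}k\ \text{ is bounded}\iff\E A_1^2\log_+|A_1|<\infty.
\end{equation}
Let $G_k$ denote the fields \eqref{eq:fourier} with standard Gaussian coefficients. They also satisfy \eqref{L} and \eqref{R}.

(a) We check \eqref{S} on any interval of length $\ell<1$. For $|z|\le\ell$ put $\omega(z)=\frac{\sin\pi z}{\pi z}$. Since $\int_{k-1/2}^{k+1/2}\cos(2\pi uz)\,du=\omega(z)\cos(2\pi kz)$, we have
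\[\int_{m+1/2}^{n+1/2}\cos(2\pi uz)\frac{du}u=\omega(z)\sum_{m<k\le n}\frac{\cos(2\pi kz)}k+O(1/m).\]
By summation by parts the sum is $O(1/(m|\sin\pi z|))$, while $1-\omega(z)=O(z^2)$. So we may drop the factor $\omega(z)$ at the cost of $O_\ell(1/m)$. Now $t_n=\log n+\gamma+O(1/n)$, where $\gamma$ is Euler's constant. Therefore $(G_k)$ satisfies \eqref{S} with the seed $\kappa(x)=\cos(2\pi e^{-\gamma}x)$. By \eqref{eq:deficit}, so does $(\tilde X_k)$.

The covariance of $G_{\le n}$ tends to $-\log|2\sin\pi(x-y)|$, locally uniformly off the diagonal of such an interval. So Theorem~\ref{thm:logcor}(ii) applies to $(G_k)$, with smooth $g$. By \eqref{eq:deficit} and Theorem~\ref{thm:invariance} its conclusions pass to $(\tilde X_k)$, with the normalizations of $(G_k)$. These are also the normalizations of $(X_k)$. A partition of unity gives convergence on the whole circle to a measure $\tilde\mu_\beta$. Since $H_n\to H$ and $\rho_\eps*H\to H$ uniformly, the assertions for $\beta\le\beta_c$ follow, with $\mu_\beta=e^{\beta H}\tilde\mu_\beta$.

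Theorem~\ref{thm:main} gives \eqref{eq:freeze} and \eqref{eq:max} for $(\tilde X_k)$ on $[\eps,1-\eps]$ and on $[-\eps,\eps]$, with constants that depend only on $\kappa$ and $\beta$. Since $\tilde\mu_{\beta_c}([-\eps,\eps])\to0$ as $\eps\to0$, the statements on the short interval show that its contribution is negligible. Hence \eqref{eq:freeze} and \eqref{eq:max} hold for $(\tilde X_k)$ on $[0,1]$.

To return to $S_n$ we must replace $f$ by $fe^{\beta H_n}$ and $h$ by $h+H_n$. If $H_n=H$ took finitely many values in $C(I)$, we could do this by absorbing indicators into $Y$. In general, for each $\eps>0$ there is a finitely valued $H'$ with $\P(\|H-H'\|_\infty\ge\eps)<\eps$, by separability. For $Y\ge0$ both sides of \eqref{eq:freeze} and \eqref{eq:max} are monotone in $f$ and $h$. Comparing with $H'\pm2\eps$ and letting $\eps\to0$ completes the proof of (a).

(b) Now $s_n\to\infty$. Write $G_k=\tilde G_k+\hat G_k$, where the two terms are independent fields of the form \eqref{eq:fourier} with Gaussian coefficients of variances $v_k$ and $1-v_k$. Fix $\beta>0$ and put
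\[Z_n=c_\beta(t_n)\int_Ie^{\beta G_{\le n}}dx,\qquad\tilde Z_n=c_\beta(t_n)\int_Ie^{\beta\tilde G_{\le n}}dx.\]
By part (a), $Z_n$ is tight. We have $Z_n=\tilde Z_n\,\nu(e^{\beta\hat G_{\le n}})$, where the probability measure $\nu$ depends only on $\tilde G$. The variance of $\hat G_{\le n}(x)$ is $s_n$ for every $x$. With $N$ an independent standard Gaussian, Jensen's inequality gives
\[\E e^{-\lambda Z_n}\le\E\exp\big(-\lambda\tilde Z_ne^{\beta\sqrt{s_n}N}\big).\]
Consequently, for $\eps>0$,
\[\E[1-e^{-\lambda Z_n}]\ge\P(\tilde Z_n>\eps)\,\E\big[1-\exp(-\lambda\eps e^{\beta\sqrt{s_n}N})\big].\]
The last factor tends to $\frac12$. Letting $n\to\infty$ and then $\lambda\to0$ shows that $\tilde Z_n\to0$ in probability.

The fields $\tilde G_k$ and $\tilde X_k$ have the same covariance, so Theorem~\ref{thm:invariance} gives $\tilde\mu_{n,\beta}(I)\to0$. For the maximum take $\beta=2$, and choose $y_n\to\infty$ so slowly that $e^{2y_n}\tilde Z_n\to0$ in probability. Proposition~\ref{prop:regularity} with $z_n=m_n-y_n$ gives $\max_I\tilde S_n-m_n\to-\infty$. Both conclusions pass to $S_n$ because $\sup_n\|H_n\|_\infty<\infty$.
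\end{proof}

\subsection{Sums of dilated stationary fields}

Let $Y_k$ be i.i.d.\ centered, continuous, stationary fields on $\R^d$ with covariance $f(|x-y|)$, where $f(0)=1$ and $f(v)=O(v^{-\delta})$ for some $\delta>0$. Assume that $Y_1(0)$ has all exponential moments and that $\E|Y_1(x)-Y_1(y)|^r\le C_r|x-y|^r$ for $r\ge2$. Let $a_k>0$ satisfy $\sum a_k^2=\infty$ and $\sum a_k^3<\infty$. Following \cite[Section 3.2]{Ju}, we set
\[X_k(x)=a_kY_k(b_kx),\qquad t_n=\sum_{k\le n}a_k^2,\qquad I=[0,1]^d.\]

\begin{theorem}\label{thm:dilations}
If $\log b_k-t_k$ is bounded, then $\max_IS_n-m_n$ is tight. If $\log b_k-t_k$ converges to some $c\in\R$, then all the conclusions of Theorem~\ref{thm:main} hold, with $\kappa(v)=f(e^cv)$.
\end{theorem}

\begin{proof}
Condition \eqref{L} follows from $\sum a_k^3<\infty$ and stationarity. Conditions \eqref{C} and \eqref{R} are verified in \cite[Section 3.2]{Ju}. So the first claim is Theorem~\ref{thm:logcor}(i).

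For the second we check \eqref{S}. The function $F(s)=f(e^s)$ is continuous, with $|F(s)-1|\le Ce^{2s}$ and $|F(s)|\le Ce^{-\delta s}$. In particular $\kappa$ is a seed. For $u\in(t_{k-1},t_k]$ put $\theta(u)=\log b_k-c-u$. Then $\theta_m:=\sup_{u>t_m}|\theta(u)|\to0$, and
\[K_n(x,y)-K_m(x,y)=\int_{t_m}^{t_n}\kappa\big(e^{u+\theta(u)}|x-y|\big)\,du.\]
The difference in \eqref{S} is therefore at most
\[\int_\R\sup_{|\theta|\le\theta_m}|F(s+\theta)-F(s)|\,ds,\]
which tends to $0$ by dominated convergence.
\end{proof}

For instance, one may take $a_k=k^{-a}$ with $\frac13<a<\frac12$ and $b_k=e^{t_k}$. The field at scale $e^{-t}$ then has about $e^{dt}$ cells, but its number of summands is only polynomial in $t$. Here it matters that the bound in Lemma~\ref{lem:comparison} does not depend on the size of the index set.

\subsection{Open questions}

We have described the positions and heights of the highest peaks, but not their shape. One expects the same cluster law as in the Gaussian case \cite{BH1}. We have also not addressed Junnila's questions on the multifractal spectrum and on the tail of the total mass.

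In the situation of Theorem~\ref{thm:fourier}(b) the centering of the maximum depends on the tail of $A_1$, and it would be interesting to find it up to $O(1)$. Finally, one may ask for a version of Lemma~\ref{lem:comparison} for dependent summands that is strong enough to cover fields from random matrix theory.

\end{document}
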